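\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{thm}{THEOREM}[section]
\newtheorem{prop}[thm]{PROPOSITION}
\newtheorem{quest}[thm]{PROBLEM}

\newcommand{\tref}[1]{Theorem~\ref{#1}}
\newcommand{\pref}[1]{Proposition~\ref{#1}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title{On limits of aspherical manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a limit of closed aspherical manifolds with a lower sectional curvature bound and an upper diameter bound is an aspherical orbifold.
\end{abstract}

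\maketitle

\section{Introduction}
A compact metric space will be called an \emph{aspherical orbifold} if it is the quotient of a contractible topological manifold by a proper isometric action of a discrete group. The action is not required to be effective or locally linear. Background on orbifolds can be found in \cite{Davis}, and on equivariant Gromov--Hausdorff convergence in \cite{FY}.

Fukaya proved in \cite{Fuk} that a limit of closed aspherical manifolds with $|\sec|\leq 1$ and bounded diameter is an aspherical orbifold. Does this remain true without the upper curvature bound? Answering a question of Petrunin, Bru\`e, Naber and Semola showed in \cite{BNS} that limits of tori are tori. Rong extended this to nilmanifolds in \cite{Rong}. He conjectured that limits of general aspherical manifolds are aspherical manifolds, under a restriction on the fundamental groups. As far as I know, these are the strongest results to date. Below we remove the upper curvature bound for arbitrary fundamental groups, and we determine when the limit orbifold has no singular points.

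The main idea is taken from Lytchak's proof that contractible orbifolds are manifolds \cite{Lyt}: if a homotopy equivalence of closed oriented manifolds factors through a third one of the same dimension, then both factors have degree $\pm 1$. In \cite{Lyt} the third manifold is an orbit. Here it is a Seifert fiber space built over the limit.

\begin{thm} \label{main}
Let $M_i$ be closed aspherical Riemannian $n$-manifolds with $\sec \geq -1$ and $\diam \leq D$, converging to $X$ in the Gromov--Hausdorff topology. Then $X$ is an aspherical orbifold $Z/\Lambda$. Moreover, along a subsequence the following hold.
\begin{enumerate}
\item $\Lambda =\pi_1(M_i)/N_i$, where $N_i$ is a finitely generated, virtually nilpotent normal subgroup of Hirsch length $n-\dim X$.
\item There are closed topological manifolds $Q_i$, Seifert fibrations $Q_i\to X$ with infranil fibers, and homotopy equivalences $M_i\to Q_i$. The compositions $M_i\to X$ are Gromov--Hausdorff approximations with errors tending to $0$.
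\end{enumerate}
\end{thm}

\begin{proof}
We pass to subsequences freely, and $\dim$ denotes covering dimension. Put $\Gamma_i=\pi_1(M_i)$, and let $\Q^w$ denote $\Q$ twisted by the orientation character. Steps 1--4 use only that $\Ric\geq -(n-1)$, that $\diam\leq D$, and that
\begin{equation} \label{ess}
\text{the image of } [M_i] \text{ in } H_n(\Gamma_i;\Q^w) \text{ is not zero.}
\end{equation}

\step{Step 1. The limit group.}
Choose points $p_i$ in the universal coverings $\tilde M_i$ and write $|\gamma|=d(p_i,\gamma p_i)$. By \cite[Section 3]{FY}, we may assume that $(\tilde M_i,p_i,\Gamma_i)$ converges to $(Y,p,G)$, where $G$ is a closed group of isometries of $Y$ and $X=Y/G$. Every sequence $\gamma_i\in \Gamma_i$ with bounded $|\gamma_i|$ subconverges to an element of $G$, and every element of $G$ is such a limit. By \cite{CN}, $G$ is a Lie group. Let $G_0$ be its identity component and set
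$$Z=Y/G_0,\qquad \Lambda =G/G_0 .$$
The discrete group $\Lambda$ acts properly on $Z$, with quotient $X$.

By the Margulis lemma of \cite[Theorem 1]{KW}, there are $\varepsilon\in (0,D)$ and $C$ with the following property. Any subgroup of $\Gamma_i$ generated by elements with $|\gamma|<\varepsilon$ has a nilpotent subgroup of index at most $C$, whose step and Hirsch length are at most $n$. We claim that there are epimorphisms $\psi_i:\Gamma_i\to \Lambda$ such that:
\begin{enumerate}
\item[(a)] if $\gamma_i\to g$ along a subsequence, then eventually $\psi_i(\gamma_i)=gG_0$;
\item[(b)] $N_i=\ker \psi_i$ is generated by elements with $|\gamma|<\varepsilon$.
\end{enumerate}
This is a form of \cite[Theorem 3.10]{FY}, and we include the argument.

Since $\tilde M_i$ is simply connected, $\Gamma_i$ is presented by the generators $S_i=\{|\gamma|<4D\}$ and the relations $ab=c$ holding among them \cite[I.8.10]{BH}. Send each element of $S_i$ to the component of an element of $G$ approximating it. The components of $G$ are open, so for large $i$ this respects the relations and defines $\psi_i$. An element with $|\gamma|\leq R$ is a product of at most $R/D+1$ elements of $S_i$, which gives (a). The group $\Lambda$ is generated by the finitely many components containing an element that moves $p$ by at most $3D$. Hence $\psi_i$ is onto for large $i$.

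Let $N_i'$ be generated by all $\gamma\in N_i$ with $|\gamma|<\varepsilon$. For fixed $R$ and large $i$,
\begin{equation} \label{short}
\gamma\in N_i \text{ and } |\gamma|\leq R \quad \text{imply} \quad \gamma \in N_i' .
\end{equation}
Indeed, a sequence of counterexamples would subconverge to some $g\in G_0$. Write $g$ as a product of elements of $G_0$ moving $p$ by less than $\varepsilon$, and approximate the factors. The approximations and the remaining error lie in $N_i'$, a contradiction.

By \eqref{short}, $N_i'$ is normal, and $\Gamma_i/N_i'$ is presented by the generators $\psi_i(S_i)$ and the images of the relations above. The sets $\psi_i(S_i)$ lie in a fixed finite subset of $\Lambda$. So we may assume that this presentation, and hence the map $\Gamma_i/N_i'\to\Lambda$, does not depend on $i$. An element of its kernel is given by a fixed word. It is therefore represented by elements $\gamma_i\in N_i$ with bounded $|\gamma_i|$, and is trivial by \eqref{short}. This proves (b).

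\step{Step 2. The Hirsch length.}
Let $A_i\subset N_i$ be a nilpotent subgroup as in the Margulis lemma. It has generators and coset representatives with $|\gamma|\leq 2C\varepsilon$. By (a), the groups $N_i$ converge to $G_0$. The limit of the $A_i$ is a closed subgroup of finite index in $G_0$, so it is $G_0$ as well. Thus $G_0$ is nilpotent. It has a unique maximal compact subgroup $K$, which is a central torus, and $G_0/K$ is simply connected. Put $m=\dim (G_0/K)$. We may assume that the Hirsch length $h$ of $N_i$ is constant, and we claim
\begin{equation} \label{hirsch}
h\leq m.
\end{equation}

Let $A_i=A_i^1\supset \dots \supset A_i^{n+1}=1$ be the lower central series. We may assume that $A_i^j$ converges to a closed normal subgroup $H^j$ of $G_0$, and that the rank $r_j$ of the abelian group $A_i^j/A_i^{j+1}$ is constant. Then $h=\sum r_j$ and $[G_0,H^j]\subset H^{j+1}$.

For $a\in A_i^j/A_i^{j+1}$, let $|a|$ be the minimum of $|\gamma|$ over the coset $a$. This function is subadditive and has finite sublevel sets. The group is generated by iterated commutators of the generators of $A_i$. So it contains $r_j$ independent elements with $|a|\leq R$, where $R\geq 2$ does not depend on $i$.

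We improve these elements by a device of Gromov \cite[Chapter 5]{Gro}. Suppose that their span contains some $b\neq 0$ with $|b|<1$. Let $l\geq 2$ be minimal with $|lb|\geq 1$, so that $|lb|<2$. Replace one basis element occurring in $b$ by $lb$. The new span has the same rank, lies in the old one, and does not contain $b$. After finitely many such steps, the basis still satisfies $|a|\leq R$, and all nonzero elements of its span satisfy $|a|\geq 1$. Limits of shortest representatives of this basis generate a discrete subgroup $\Z^{r_j}$ of $H^j/H^{j+1}$.

Let $L^j$ be the smallest connected subgroup of $G_0/K$ containing the image of $H^j$. It is normal, and the image of $H^j$ is closed and cocompact in it \cite[Chapter II]{Rag}. Hence the homomorphism $H^j/H^{j+1}\to L^j/L^{j+1}$ is proper. So the simply connected nilpotent group $L^j/L^{j+1}$ contains a discrete $\Z^{r_j}$, and has dimension at least $r_j$. Summing over $j$ gives \eqref{hirsch}.

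\step{Step 3. An upper bound for $\dim X$.}
We claim that
\begin{equation} \label{upper}
\dim X\leq n-m,
\end{equation}
and that equality is possible only if $K$ is trivial and the sequence $\tilde M_i$ does not collapse.

A compact Lie group has countably many conjugacy classes of closed subgroups. By the slice theorem \cite{Pal}, $X$ is therefore a countable union of compact sets $B$ of constant orbit type $G/L$, such that $B\times G/L$ embeds into $Y$ as a union of orbits. This product has dimension $\dim B+\dim (G/L)$. The identity component $L_0$ lies in $K$. If $L_0\neq K$, then $\dim (G/L)\geq m+1$. If $L_0=K$, then $\dim (G/L)=m$, and the orbits lie in $\Fix(K)$ because $K$ is normal in $G$. The countable sum theorem for dimension yields
$$\dim X\leq \max \{ \dim Y-1,\ \dim \Fix (K)\} -m .$$

The Hausdorff dimension of $Y$ is at most $n$, and at most $n-1$ if the $\tilde M_i$ collapse \cite{CC1}. This gives \eqref{upper}, with strict inequality in the collapsed case. In the non-collapsed case, the manifold points of $Y$ form a connected dense open set, whose complement has dimension at most $n-2$ \cite{CC1, CC2}. By Newman's theorem \cite{Dress}, a nontrivial periodic homeomorphism of a connected manifold has a nowhere dense fixed point set. So if $K$ is not trivial, then $\dim \Fix (K)\leq n-1$, and \eqref{upper} is strict again.

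\step{Step 4. A lower bound for $\dim X$.}
Choose in each $\Gamma_i$-orbit one point $x$ with $d(p_i,x)\leq D$. Let $f_i(x)\in Z$ be the image of a point of $Y$ approximating $x$. Extend this to a map $f_i:\tilde M_i\to Z$, in general discontinuous, by $f_i(\gamma x)=\psi_i(\gamma)f_i(x)$. For each $\delta>0$ and all large $i$,
\begin{equation} \label{osc}
d(x,x')\leq \delta \quad \text{implies} \quad d(f_i(x),f_i(x'))\leq 2\delta .
\end{equation}
Otherwise, by equivariance, there would be counterexamples $x_i$, $\gamma_ix_i''$, where $x_i$ and $x_i''$ are among the chosen points. We may assume that $x_i\to y$, $x_i''\to y''$ and $\gamma_i\to g$. Then $d(y,gy'')\leq \delta$. By (a), the images under $f_i$ converge to the projections of $y$ and $gy''$, a contradiction.

Put $k=\dim X$. Every $z\in Z$ has a $\Lambda_z$-invariant open neighborhood which is disjoint from its translates by elements outside the finite stabilizer $\Lambda_z$. Refine the images of these neighborhoods to a finite open cover of $X$ of multiplicity at most $k+1$, and lift it to these neighborhoods and their translates. We obtain a $\Lambda$-invariant, locally finite open cover of $Z$ of multiplicity at most $k+1$. Its nerve $\cK$ has dimension at most $k$, and $\Lambda$ acts on $\cK$ without inversions and with finite stabilizers.

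This cover has a positive Lebesgue number. By \eqref{osc}, the interiors of the preimages of its members under $f_i$ cover $\tilde M_i$ for large $i$. An invariant partition of unity now gives a continuous $\Gamma_i$-equivariant map $\tilde M_i\to \cK$. Consequently, the classifying map of $M_i$ factors through the Borel construction:
$$M_i\to (\cK\times E\Gamma_i)/\Gamma_i \to B\Gamma_i .$$
The stabilizer in $\Gamma_i$ of any simplex contains $N_i$ with finite index. It is thus virtually nilpotent of Hirsch length $h$, and its homology with coefficients in $\Q^w$ vanishes above degree $h$. By the spectral sequence of the skeleton filtration, the homology of the middle space vanishes above degree $k+h$. So \eqref{ess} forces $n\leq k+h$.

Together with \eqref{hirsch} and \eqref{upper} we get
$$n\leq k+h\leq (n-m)+m .$$
Hence equality holds everywhere. The $\tilde M_i$ do not collapse, $K$ is trivial, and $\dim G_0=h=n-\dim X$. In particular, (1) holds. Since $G_0$ has no nontrivial compact subgroup, it acts freely. So $Y\to Z$ is a principal bundle with contractible structure group, and
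\begin{equation} \label{prod}
Y \text{ is homeomorphic to } \R^h\times Z .
\end{equation}

\step{Step 5. The spaces $Y$ and $Z$ are manifolds.}
This step follows the approach of \cite{BNS}, and it is the only one that uses $\sec\geq -1$. The space $Y$ is an Alexandrov space and a non-collapsed limit of Riemannian manifolds with a lower sectional curvature bound. By \cite{Kap}, all iterated spaces of directions of $Y$ are homeomorphic to spheres. By \cite{Per}, every point of an Alexandrov space has a neighborhood homeomorphic to the cone over its space of directions. In particular, $Y$ is a topological manifold.

If $Z$ is a point, we are done. Otherwise we use the following fact. For a free isometric circle action on an Alexandrov space, the space of directions at a point is the spherical suspension of the space of directions of the quotient (\cite[Proposition 4]{GGS}, \cite{HS}). The same then holds for a free proper isometric action of $\R$, since we may first divide by $\Z\subset \R$.

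If $h>0$, apply this to a central subgroup $\R\subset G_0$. The simply connected nilpotent group $G_0/\R$ acts freely and properly on the Alexandrov space $Y/\R$, so we can repeat the argument. For $y\in Y$ over $z\in Z$, we find that $\Sigma_yY$ is the $h$-fold suspension of $\Sigma_zZ$. Hence $\Sigma_zZ$ is an iterated space of directions of $Y$, and so a sphere. Therefore $Z$ is a topological manifold.

\step{Step 6. A model for $M_i$.}
From now on we use that the $M_i$ are aspherical and that $Y$ is a manifold. Fix a large $i$ and write $M=M_i$ and $\Gamma=\Gamma_i$. The group $\Gamma$ is torsion-free. The maximal normal nilpotent subgroup $N$ of $N_i$ has finite index in $N_i$ and is normal in $\Gamma$. It is a lattice in a simply connected nilpotent Lie group $\cN$ of dimension $h$. The group $\Gamma/N$ acts properly and cocompactly on $Z$.

For such data, the Seifert construction \cite[Chapter 7]{LR} provides a proper cocompact action of $\Gamma$ on $\cN\times Z$ with the following properties. It covers the action on $Z$, it normalizes the left translations by $\cN$, and $N$ acts by left translations. This action is free, because $\Gamma$ is torsion-free. By \eqref{prod}, $\cN\times Z$ is homeomorphic to $Y$. Thus
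$$Q=(\cN\times Z)/\Gamma$$
is a closed connected topological $n$-manifold. The projection $Q\to X$ is a Seifert fibration, whose fibers are the infranilmanifolds $\cN/\Gamma_z$.

By \eqref{prod}, $Z$ is locally contractible, and it is uniformly so by cocompactness. Take a triangulation of $M$ of small mesh $\delta$ and restrict $f_i$ to the vertices in $\tilde M$. By \eqref{osc}, we can extend this restriction over the skeleta, one free orbit of simplices at a time. We get a continuous equivariant map $F:\tilde M\to Z$. Letting $\delta$ tend to $0$ slowly with $i$, we can make the distance between $F$ and $f_i$ tend to $0$. So $F$ induces approximations $M_i\to X$ as required in (2).

Pull back $\cN\times Z\to Z$ by $F$ and divide by $\Gamma$. The result is a bundle over $M$ with contractible fiber $\cN$, so it has a section. Hence $F$ lifts to an equivariant map $\tilde M\to\cN\times Z$, which induces a map $f:M\to Q$. Let $u:Q\to B\Gamma=M$ classify the covering $\cN\times Z\to Q$. Then $u\circ f$ is covered by an equivariant self-map of the contractible space $\tilde M$. It is therefore homotopic to the identity.

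\step{Step 7. The degree argument.}
We may assume that $u_*f_*$ is the identity of $\Gamma$. Let $\Gamma'\subset \Gamma$ be the subgroup of finite index on which both $w_1(M)$ and $f^*w_1(Q)$ vanish. Let $M'$ and $Q'$ be the coverings of $M$ and $Q$ corresponding to $\Gamma'$ and $f_*\Gamma'$. Both are orientable, and we have lifts
$$M'\xrightarrow{\ f'\ } Q'\xrightarrow{\ u'\ } M' ,$$
whose composition is a homotopy equivalence. It follows that $H_n(Q';\Z)\neq 0$, so $Q'$ is closed. Moreover, $\deg u'\cdot \deg f'=\pm 1$, so $f'$ has degree $\pm1$.

By Poincar\'e duality, a map of degree $\pm 1$ is surjective on homology with arbitrary local coefficients \cite[Lemma 2.2]{Wall}. Since $f'$ is an isomorphism on fundamental groups, the homology of $\tilde M$ surjects onto that of the universal covering of $Q$. Thus $Q$ is aspherical, and $\pi_1(Q)$ is torsion-free.

The kernel of $u_*$ intersects the finite index subgroup $f_*\Gamma'$ trivially. So it is finite, hence trivial. Therefore $u$ and $f$ are homotopy equivalences, which proves (2). Finally, $\cN\times Z$ is the universal covering of $Q$. Hence $Z$ is contractible.
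\end{proof}

Singular points do occur: a flat Klein bottle collapses to an interval. The next result says exactly when they are absent. A group has \emph{unique roots} if $a^l=b^l$ with $l\geq 1$ implies $a=b$. Torsion-free nilpotent groups and bi-orderable groups are examples.

\begin{prop} \label{manifold}
In \tref{main}, the action of $\Lambda$ on $Z$ is free modulo its kernel if and only if every element of finite order in $\Lambda$ has a finite conjugacy class. In this case $X$ is a closed aspherical topological manifold. The condition holds whenever the groups $\pi_1(M_i)$ have unique roots.
\end{prop}

\begin{proof}
A group acting freely and properly on a contractible manifold is torsion-free. So if the action is free modulo its kernel, all elements of finite order lie in this kernel, which is finite and normal.

Conversely, let $\lambda$ have finite order and a finite conjugacy class. Since all stabilizers are finite, it suffices to show that $\lambda$ acts trivially. We argue as in \cite{Lyt}; compare also \cite{Dress}. The centralizer of $\lambda$ acts cocompactly, so $\lambda$ has bounded displacement. If $\lambda$ acts nontrivially, we may assume that it acts with prime order $q$. Let $\pi:Z\to W=Z/\langle \lambda\rangle$ be the projection and put $k=\dim Z$.

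The manifold $Z$ is uniformly contractible, by cocompactness. Map $W$ to the nerve of a uniformly bounded open cover of finite multiplicity. Send each vertex to a point of $Z$ over the corresponding member of the cover, and extend over the skeleta. This gives a map $s:W\to Z$ such that $s\circ \pi$ has bounded distance from the identity. By uniform contractibility, both $s\circ\pi$ and $\lambda$ are properly homotopic to the identity. Hence $\lambda$ preserves the orientation, and
$$\pi^*:H^k_c(W;\Z/q)\to H^k_c(Z;\Z/q)=\Z/q$$
is surjective.

On the other hand, $\Fix(\lambda)$ has dimension less than $k$, by Newman's theorem. So $H^k_c(W;\Z/q)$ is generated by classes supported in balls that are evenly covered by $\pi$. Each of them pulls back to a multiple of $q$. Thus $\pi^*=0$, a contradiction.

Assume now that $\Gamma=\Gamma_i$ has unique roots, and let $N\subset \cN$ be as in Step 6. Conjugation by elements of $\Gamma$ extends to $\cN$. An element of finite order in $\Lambda$ is the image of some $\gamma\in\Gamma$ with $\gamma^l\in N$. Let $\nu\in \cN$ be the unique $l$-th root of $\gamma^l$. It is fixed under conjugation by $\gamma$. So the automorphism $\beta(a)=\nu^{-1}(\gamma a\gamma^{-1})\nu$ of $\cN$ fixes $\nu$ and satisfies $\beta^l=1$.

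By uniqueness of roots, any element of $N$ commuting with $\gamma^l$ commutes with $\gamma$. These elements form a lattice in the centralizer of $\nu$ in $\cN$. Hence $\beta$ is the identity on the kernel of $\ad(\log \nu)$. This nilpotent operator preserves the image of $\beta-1$ in the Lie algebra, and this image contains no nonzero vector fixed by $\beta$. It follows that $\beta=1$. Consequently, $(a\gamma)^l=(a\nu)^l$ for all $a\in N$.

The $l$-th roots in $\cN$ of elements of $N$ lie in a lattice containing $N$, hence in finitely many cosets of $N$. So all $g$ in a subgroup of finite index of $\Gamma$ satisfy $g\nu g^{-1}=a\nu$ for some $a\in N$. For such $g$,
$$(g\gamma g^{-1})^l=(a\nu)^l=(a\gamma)^l ,$$
and thus $g\gamma g^{-1}=a\gamma$. The image of $\gamma$ in $\Lambda$ therefore has a finite conjugacy class.
\end{proof}

Much of the proof of \tref{main} survives under weaker assumptions. A closed manifold satisfying \eqref{ess} is called \emph{rationally essential}. Any closed oriented manifold with a map of nonzero degree to a closed oriented aspherical manifold is an example. For aspherical manifolds, the non-collapsing statement below is already a consequence of \cite{Guth}.

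\begin{prop} \label{ricci}
Let $M_i$ be closed rationally essential $n$-manifolds with $\Ric\geq -(n-1)$ and $\diam\leq D$, converging to $X$. Let $(Y,G)$ be an equivariant limit of the universal coverings, and put $Z=Y/G_0$ and $\Lambda=G/G_0$.
\begin{enumerate}
\item The universal coverings do not collapse. The group $G_0$ is simply connected and nilpotent, has dimension $n-\dim X$, and acts freely on $Y$. Assertion (1) of \tref{main} holds.
\item If $\sec\geq -1$, then $Z$ is a topological manifold.
\item If the $M_i$ are aspherical and $Y$ is a topological manifold, then $Y$ and $Z$ are contractible, and assertion (2) of \tref{main} holds.
\end{enumerate}
\end{prop}

\begin{proof}
Steps 1--4 above prove (1), and Step 5 proves (2). Steps 6 and 7 use the curvature assumption only through Steps 1--4 and the fact that $Y$ is a manifold. This proves (3).
\end{proof}

The space $Y$ is a manifold if $n\leq 3$ \cite{ST}, or if the universal coverings satisfy a uniform Reifenberg condition \cite{CC1}. Rational coefficients are needed in \pref{ricci}. Indeed, the round lens spaces $S^3/\Z_q$ are essential over $\Z$, and the limit of their deck groups is a circle.

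Rong's conjecture also has a differentiable version, for Ricci curvature with a local Reifenberg condition \cite{Rong}. Our argument produces no smooth structure on $X$ and does not settle that version. Two further questions remain open here. An affirmative answer to the first would follow from the Borel conjecture.

\begin{quest}
In \tref{main}, is $M_i$ homeomorphic to $Q_i$ for large $i$?
\end{quest}

\begin{quest}
In \tref{main}, is the action of $\Lambda$ on $Z$ locally linear?
\end{quest}

\end{document}
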